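\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\varepsilon}
\def\jx{\langle x\rangle}
\def\jt{\langle t\rangle}
\def\js{\langle s\rangle}
\def\jk{\langle k\rangle}
\def\fa{\mathfrak{a}}
\def\D{\mathcal{D}}
\def\J{\mathcal{J}}
\def\uo{u^{\mathrm{out}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Emission of solitons by an internal mode]{Radiation damping and emission of infinitely many solitons for the $1$d cubic Schr\"odinger equation with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small ground states of the $1$d cubic Schr\"odinger equation with a compactly supported potential that has two bound states. For small compactly supported perturbations we prove, globally in time, that the internal mode decays at the sharp rate $t^{-1/2}$, and we compute the wave that it radiates.

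In the focusing case this wave need not disperse. For an open set of potentials and ground states, every sufficiently small perturbation exciting the internal mode produces infinitely many solitons. Their amplitudes decrease geometrically, and their velocities accumulate at the velocity selected by the Fermi golden rule. Full asymptotic stability therefore fails, and so does resolution into finitely many solitons, for data that are small in the Schwartz class. For another open set of potentials the solution converges to a ground state uniformly on the line. The two regimes are distinguished by the zeros of an explicit confluent hypergeometric function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of small solutions of
\begin{equation}\label{NLS}
i\partial_tu+\partial_{xx}u-V(x)u+2\sigma|u|^2u=0,\qquad (t,x)\in\R\times\R,
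\end{equation}
where $\sigma=1$ (focusing) or $\sigma=-1$ (defocusing). If $H=-\partial_{xx}+V$ is generic and has at most one eigenvalue, small localized solutions split into at most one standing wave and a remainder that decays in $L^\infty$. We treat the next case, that of two eigenvalues, in which the ground state has an internal mode. We have two goals. The first is to describe the damping of this mode for all times, in spite of the long-range nonlinearity. The second is to decide whether the radiation created by the damping disperses.

\subsubsection*{Assumptions on $V$}
\begin{itemize}
\item[(H1)] $V\in C_c^\infty(\R;\R)$ is generic, that is, $Hh=0$ has no bounded solution $h\neq0$. Moreover $H$ has exactly two eigenvalues $E_0<E_1<0$, with real normalized eigenfunctions $\phi_0>0$ and $\phi_1$.
\item[(H2)] $2E_1-E_0=k_*^2$ with $k_*>0$.
\item[(H3)] (Fermi golden rule.) The constants $C_\pm$ defined by
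\[
(H-k_*^2-i0)^{-1}(\phi_0\phi_1^2)=C_\pm e^{ik_*|x|}+o(1),\qquad x\to\pm\infty,
\]
are nonzero.
\end{itemize}
We set
\begin{equation}\label{defD}
\mathcal C:=|C_+|^2+|C_-|^2,\qquad D:=\int\big(\phi_0^4-8\phi_0^2\phi_1^2+4\phi_1^4\big)\,dx.
\end{equation}
For small $\delta>0$, $Q_\delta=\delta\phi_0+O(\delta^3)$ denotes the positive ground state with $\|Q_\delta\|_{L^2}=\delta$.

\subsection{Background and previous results}
For $V=0$, small data in $H^{1,1}$ decay like $t^{-1/2}$ and undergo modified scattering \cite{HN}. This was extended to potentials without bound states by Naumkin \cite{N}, Delort \cite{Del}, Germain-Pusateri-Rousset \cite{GPR}, Chen-Pusateri \cite{CP} and Stewart \cite{St}. One of the stated motivations of \cite{CP} is the stability of solitons. In that direction, Chen \cite{Ch} treated \eqref{NLS} with one bound state, and Collot-Germain \cite{CG} treated solitary waves without internal modes. These are results of \emph{full asymptotic stability}: the solution is a modulated solitary wave plus a term that decays uniformly in space.

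An internal mode is damped through its nonlinear resonance with the continuous spectrum. This mechanism goes back to Sigal \cite{Si}, Buslaev-Perelman \cite{BP} and Soffer-Weinstein \cite{SW1}. It leads to full asymptotic stability in three dimensions \cite{TY,SW2}, and in one dimension for nonlinearities vanishing to high order \cite{BP}. For cubic terms in one dimension, the available results are local in space or in time. Virial methods give convergence on compact sets, without a rate; see Kowalczyk-Martel-Mu\~noz \cite{KMM}, Martel \cite{Ma} and, for \eqref{NLS} itself under a repulsivity condition, Cuccagna-Maeda \cite{CM}. Delort-Masmoudi \cite{DM} obtained dispersive bounds near the $\phi^4$ kink on long finite time intervals. Recently Chen-Diebou-Kairzhan-Pusateri \cite{CDKP} gave a global description of the internal mode, and proved scattering, for Klein-Gordon equations whose non-localized nonlinearity is quartic. They point to the cubic problem as open.

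In $H^1$ full asymptotic stability fails in the focusing case for a trivial reason: one can put small solitons into the data. Weighted norms are expected to remove this obstruction, because small solitons are large in such norms; see \cite[Section 2.1]{Ge}. We show that an internal mode defeats this expectation, since it creates the solitons dynamically. Infinite soliton trains have been constructed from prescribed asymptotics \cite{LLT}, and for $V=0$ there are exceptional Schwartz data with infinitely many Zakharov-Shabat eigenvalues \cite{Zh}. In our setting the data are small and localized, and the infinite train appears for all directions of perturbation outside a subspace of codimension two.

\subsection{Ideas of the proof}
The internal mode has amplitude $|z_1|\sim t^{-1/2}$. Its square radiates a wave
\begin{equation}\label{introwave}
\frac{c}{2k_0}\,(t+t_0)^{-1+i\gamma}e^{ik_0|x|-ik_0^2t}.
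\end{equation}
The constants $c$ and $\gamma$ do not become small with the size $\e$ of the perturbation, which enters only through $t_0\simeq\e^{-2}$. In the frame moving with velocity $2k_0$, the emitted wave has the profile $c|y|^{-1+i\gamma}$. This profile is invariant under the scaling of the cubic equation. Thus an arbitrarily small perturbation leads to a large-data problem along the rays $x=\pm2k_0t$.

The first step is to prove that this large-data region does not act back on the bound states. We cannot use any decay in $L^\infty$, since it may be false. Instead we use the integrability of \eqref{NLS} outside the support of $V$. Along a curve $x=R(t)\sim\log t$, the Weyl function $m(t,k)$ of the Zakharov-Shabat problem on $(R(t),\infty)$ solves a Riccati equation. The whole effect of the exterior cubic term on the interior can be expressed through the values of $m$ on the line $e^{-i\pi/4}\R$. There the Riccati equation is parabolic, and the poles produced by solitons are far away. This step builds on the global relation for half-line problems \cite{BFS,FIS}, which has also been used to design nonreflecting boundary conditions \cite{Zheng}. We combine it with improved local decay, which is also central in \cite{CP}, and with a nonlinear profile in the spirit of \cite{GNT,CM}.

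The second step is to insert \eqref{introwave} into the time part of the Lax pair. We find that the inverse transmission coefficient of the exterior problem converges as $t\to\infty$. Its limit is uniformly close to a confluent hypergeometric function, which can have a geometric sequence of zeros.

In the last step we show that these zeros are solitons. All local limits of $u$ at spatial infinity are reflectionless, in analogy with Remling's theorem \cite{Re}, and Liouville's theorem identifies them.

\subsection{Results}
We consider data
\begin{equation}\label{data}
u(0)=Q_\delta+\e f,\qquad f\in C_c^\infty(\R;\C).
\end{equation}
In Section \ref{sec:prelim} we construct a profile $\Phi(z)=z_0\phi_0+z_1\phi_1+O(|z|^3)$, $z\in\C^2$, with $\Phi(\delta e^{i\theta},0)=e^{i\theta}Q_\delta$, and we write $u=\Phi(z)+\eta$. The coordinate $z_1$ is the amplitude of the internal mode. Initially $z_1=\e\ell_\delta(f)+O(\e^2)$, where $\ell_\delta(f)=\int f\phi_1+O(\delta^2\|f\|_{L^2})$ is real-linear. The condition $\ell_\delta(f)\ne0$ excludes a subspace of real codimension two. We fix $0<\kappa<\frac14\sqrt{-E_1}$ and let
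\begin{equation}\label{defR}
T=T(t):=t+\e^{-2},\qquad R=R(t):=\frac4\kappa\log T .
\end{equation}

\begin{thm}[Radiation damping]\label{thm1}
Assume {\rm(H1)--(H3)} and let $\sigma=\pm1$. There are $\delta_0>0$ and smooth functions $k_0,\Gamma,c_\pm,\gamma$ of $\delta\in(0,\delta_0)$, with
\begin{equation}\label{constants}
k_0=k_*+O(\delta^2),\quad \Gamma=16k_*\mathcal C\delta^2+O(\delta^4),\quad
c_\pm=\frac{|C_\pm|+O(\delta^2)}{4\mathcal C\delta},\quad
\gamma=\frac{\sigma D+O(\delta^2)}{16k_*\mathcal C\delta^2},
\end{equation}
such that the following holds. Let $\delta<\delta_0$, $\ell_\delta(f)\neq0$ and $0<\e<\e_0(\delta,f)$. Then the solution of \eqref{NLS}, \eqref{data} has the form $\Phi(z)+\eta$ for all $t\ge0$, and $|z_0(t)|\to\delta_\infty=\delta+O(\e^{1/3})$. For some $t_0\simeq\e^{-2}$,
\begin{equation}\label{damping}
|z_1(t)|^2=\frac{1+O\big(\e^{1/3}(1+\e^2t)^{-1/8}\big)}{\Gamma\,(t+t_0)},\qquad
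\|e^{-\kappa|x|}\eta(t)\|_{H^1}\lesssim\frac1{t+t_0}+\frac{\e^{2/3}}{\jt^{9/8}} .
\end{equation}
Moreover, for some $\theta_\pm\in\R$ and for $R(t)-1\le\pm x\le R(t)$,
\begin{equation}\label{outgoing}
|u-\uo|+|\partial_x(u-\uo)|\lesssim\frac{\e^{1/5}}{\jt^{17/16}},\qquad
\uo:=\frac{c_\pm e^{i\theta_\pm}}{2k_0}(t+t_0)^{-1+i\gamma}e^{ik_0|x|-ik_0^2t}.
\end{equation}
In \eqref{damping} and \eqref{outgoing} the constants are evaluated at $\delta_\infty$.
\end{thm}

To describe what becomes of $\uo$ we need a special function. For $c>0$ and $\gamma\in\R$ put $\nu=\sqrt{c^2+\gamma^2/4}$ and $\alpha_\pm=i(\gamma/2\pm\nu)$. With $\mathrm U$ denoting Tricomi's function, define for $\Im\lambda\geq0$, $\lambda\neq0$,
\begin{equation}\label{model}
\fa(\lambda):=(-i\lambda)^{\alpha_+}\mathrm U(\alpha_+,1+2i\nu,-i\lambda),\qquad
\vartheta:=\frac1{4\nu}\log\frac{(\nu+\frac\gamma2)\sinh\pi(\nu+\frac\gamma2)}{(\nu-\frac\gamma2)\sinh\pi(\nu-\frac\gamma2)} .
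\end{equation}
We write $\fa_\pm,\vartheta_\pm$ when $(c,\gamma)=(c_\pm(\delta),\gamma(\delta))$. Here is the main result.

\begin{thm}[Fate of the radiation]\label{thm2}
In the setting of Theorem \ref{thm1}, let $\sigma=1$ and let $\e_0(\delta,f)$ be small enough.
\begin{itemize}
\item[(i)] If $\fa_+$ or $\fa_-$ has a zero with $\Im\lambda>0$, then
\[
\liminf_{t\to\infty}\|u(t)\|_{L^\infty(|x|\ge R(t))}\gtrsim\e^2 .
\]
In particular $Q_\delta$ is not fully asymptotically stable.
\item[(ii)] Suppose that $0<|\vartheta_+|<\pi/2$ and that $\fa_+$ has no real zero. Then $u$ contains infinitely many solitons. More precisely, for all large $j\in\mathbb N$ there are $\mu_j>0$, pairwise distinct velocities $v_j$, and functions $\theta_j(t)$ and $x_j(t)=v_jt+o(t)$ such that
\begin{equation}\label{solitons}
\lim_{t\to\infty}e^{-i\theta_j(t)}u\big(t,x_j(t)+y\big)=\mu_j\,e^{iv_jy/2}\sech(\mu_jy)
\end{equation}
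locally uniformly in $y$. With $k_0$ and $\nu$ evaluated at $\delta_\infty$,
\begin{equation}\label{geometric}
\mu_j\simeq|v_j-2k_0|\simeq\e^2e^{-\pi j/\nu}.
\end{equation}
The same holds on the left, with $\fa_-$, $\vartheta_-$ and $v_j\to-2k_0$.
\item[(iii)] Suppose that, for both signs, $|\vartheta_\pm|>\pi/2$ and $\fa_\pm$ has no zero with $\Im\lambda\ge0$. Then
\[
\lim_{t\to\infty}\inf_{\theta}\|u(t)-e^{i\theta}Q_{\delta_\infty}\|_{L^\infty(\R)}=0 .
\]
\end{itemize}
\end{thm}

The hypotheses can be checked in terms of the number $D$ in \eqref{defD}.

\begin{thm}[Both regimes occur]\label{thm3}
Assume {\rm(H1)--(H3)} and $\sigma=1$. There is $A>1$, locally uniform in $V$, such that the following holds.
\begin{itemize}
\item[(a)] If $\delta<1/A$ and $|D|<\delta/A$, then case {\rm(i)} holds. If also $|D|>A\delta^2$, then case {\rm(ii)} holds on both sides.
\item[(b)] If $|D|>16k_*$, then case {\rm(iii)} holds for all small $\delta$.
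\end{itemize}
There are potentials satisfying {\rm(H1)--(H3)} with $D=0$, and others with $|D|>16k_*$. For every small $\delta$ there are such potentials with $A\delta^2<|D|<\delta/A$.
\end{thm}

We add some comments.
\begin{enumerate}
\item {\bf Small data.} For a fixed potential with $D=0$, no small ground state is fully asymptotically stable. Since the data \eqref{data} can be arbitrarily small in $H^{1,1}$, the picture of \cite{CP,Ch} does not extend to two bound states.
\item {\bf Robustness.} The conditions in (a) and (b) are open in $(V,\delta)$, among potentials supported in a fixed interval. The outcome does not depend on $f$, as long as $\ell_\delta(f)\neq0$.
\item {\bf Scope.} The proof uses that \eqref{NLS} is exactly integrable for large $|x|$, so it does not cover the $\phi^4$ kink. We do not obtain a rate in (iii), or a modified scattering formula for the dispersive part.
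\end{enumerate}

\subsection{Organization}
Section \ref{sec:prelim} introduces the Jost functions, the profile and the modulation equations. Section \ref{sec:lin} contains the linear estimates, and Section \ref{sec:ext} the analysis of the exterior cubic term. Theorem \ref{thm1} is proved in Section \ref{sec:damp}, and Theorem \ref{thm2} in Sections \ref{sec:trans} and \ref{sec:sol}. The appendices treat the function $\fa$ and prove Theorem \ref{thm3}.

\subsection*{Notation}
We write $\jx=(1+x^2)^{1/2}$, $(g,h)=\int g\bar h$, $\langle g,h\rangle=\Re(g,h)$ and $P_c=1-\sum_j(\cdot,\phi_j)\phi_j$. We set $N(u)=-2\sigma|u|^2u$, so that \eqref{NLS} reads $iu_t=Hu+N(u)$. The space $\Sigma$ consists of the smooth functions whose derivatives of all orders are $O(e^{-4\kappa|x|})$. We fix $L$ such that $V$ and $f$ are supported in $(-L,L)$. We also fix a smooth $\rho$ with $\rho=0$ for $x\le L$ and $\rho=1$ for $x\ge L+1$, and $\varpi\in C_c^\infty((0,1))$ with integral one. Implicit constants never depend on $\e$ or $t$. They may depend on $\delta$ and $f$, except in expansions in powers of $z$, $I_0$ or $\delta$.

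\section{Jost functions, the nonlinear profile and modulation}\label{sec:prelim}

\subsection{Jost functions}
The solution of \eqref{NLS}, \eqref{data} is global, smooth in time with values in the Schwartz class, and bounded in $H^1$. For $x\ge L$ it solves the integrable cubic equation. For such $x$ and for $\Im k\ge0$, let $\psi=(b,a)^T$ be the Jost function of the Zakharov-Shabat system \cite{ZS}:
\begin{equation}\label{laxx}
b_x=-ikb-ua,\qquad a_x=\sigma\bar ub,\qquad (b,a)\to(0,1)\ \text{ as }x\to+\infty .
\end{equation}
It is analytic for $\Im k>0$ and continuous up to the real axis. As $k\to\infty$ we have $b=iu/k+O(k^{-2})$ and $a=1+O(k^{-1})$, locally uniformly in $t$. The second half of the Lax pair is
\begin{equation}\label{laxt}
b_t=(-ik^2+i\sigma|u|^2)b-(iu_x+ku)a,\qquad a_t=\sigma(k\bar u-i\bar u_x)b-i\sigma|u|^2a .
\end{equation}
We always work on the right half-line. The left one is handled by $x\mapsto-x$.

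\subsection{The profile}
For $z\in\C^2$ let $I_j=|z_j|^2$. Primes on $\Phi$, $X$, $S$, $Y$ and $N$ denote real differentials.

\begin{lem}\label{lem:profile}
Near $0\in\C^2$ there are a real-analytic $\Sigma$-valued map $\Phi(z)=z_0\phi_0+z_1\phi_1+O(|z|^3)$ and real-valued analytic functions $\Omega_j(I_0,I_1)$ with the following properties. First, $\Phi(e^{i\theta}z)=e^{i\theta}\Phi(z)$, $\Phi(\delta,0)=Q_\delta$, and $\langle i\Phi'w,\Phi'\tilde w\rangle=\Re(iw\cdot\overline{\tilde w})$ for $w,\tilde w\in\C^2$. Second, if
\[
X(z):=-i(\Omega_0z_0,\Omega_1z_1),\qquad S(z):=H\Phi+N(\Phi)-i\Phi'X,
\]
then $\langle S,\Phi'w\rangle=0$ for all $w$, and $S=S_2+O(|z_1|^3)$ in $\Sigma$, where
\begin{equation}\label{S2}
S_2=\bar z_0z_1^2\,G_+(I_0)+z_0|z_1|^2G_0(I_0)+z_0^3\bar z_1^2\,G_-(I_0).
\end{equation}
Third, $G_+(0)$ and $G_0(0)$ lie in the range of $P_c$, and for some $\phi_+\in\Sigma$,
\begin{equation}\label{birkhoff}
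\begin{gathered}
G_+(0)=(H-k_*^2)\phi_+-2\sigma\phi_0\phi_1^2,\\
\Omega_j=E_j-2\sigma\Big(I_j\int\phi_j^4+2I_{1-j}\int\phi_0^2\phi_1^2\Big)+O(|z|^4).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Since $2E_0-E_1$ is not in the spectrum of $H$, the implicit function theorem in exponentially weighted spaces gives real $h_0,h_1,h_2\in\Sigma$ and real $\lambda_0,\lambda_1$, analytic in $s$ near $0$, such that
\begin{gather*}
Hh_0-2\sigma sh_0^3=\lambda_0h_0,\qquad Hh_1-2\sigma sh_0^2(2h_1+sh_2)=\lambda_1h_1,\\
Hh_2-2\sigma h_0^2(2sh_2+h_1)=(2\lambda_0-\lambda_1)h_2,
\end{gather*}
with $(h_j,\lambda_j)=(\phi_j,E_j)$ at $s=0$ for $j=0,1$. Take $s=|z_0|^2$ and $\Phi^\flat=z_0h_0+z_1h_1+z_0^2\bar z_1h_2$. With $X^\flat=-i(\lambda_0z_0,\lambda_1z_1)$, the three equations say that
\begin{equation}\label{flat}
H\Phi^\flat+N(\Phi^\flat)-i(\Phi^\flat)'X^\flat=O(|z_1|^2).
\end{equation}

The image of $\Phi^\flat$ is a four-dimensional manifold that is symplectic for $\langle i\cdot,\cdot\rangle$ and invariant under phase rotations. The restrictions to it of the mass and of the energy $(Hu,u)-\sigma\|u\|_{L^4}^4$ Poisson commute. Their quadratic parts are $I_0+I_1$ and $E_0I_0+E_1I_1$. We now use the theorem of R\"ussmann and Vey \cite{Ru,Ve}: two commuting analytic functions on $\C^2$ whose quadratic parts span the same space as $I_0,I_1$, and which have no linear part, are functions of $(I_0,I_1)$ in suitable analytic canonical coordinates tangent to the given ones. Let $\Phi$ be the parametrization by these coordinates, and let $\Omega_j$ be the derivative of the energy with respect to $I_j$. This definition gives $\langle S,\Phi'w\rangle=0$.

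The mass generates a $2\pi$-periodic flow, so it equals $I_0+I_1$ and $\Phi$ is gauge equivariant. The differentials of mass and energy are dependent exactly on $\{z_0z_1=0\}$. Hence the ground states still form the set $\{z_1=0\}$. A canonical twist $z\mapsto e^{i\theta(|z|^2)}z$ makes $\Phi(\delta,0)$ positive. By \eqref{flat} and the orthogonality, $S=O(|z_1|^2)$. Analyticity and equivariance then give \eqref{S2}.

Finally, $S=O(|z|^3)$ and the orthogonality imply $(S,\phi_j)=O(|z|^5)$. The coefficient of $z_jz_l\bar z_n$ in $S$ is the sum of two terms. One is $H-E_j-E_l+E_n$ applied to the corresponding coefficient of $\Phi$. The other is the corresponding coefficient of $N(z_0\phi_0+z_1\phi_1)-\sum_j(\Omega_j-E_j)z_j\phi_j$. The monomial $\bar z_0z_1^2$ gives the first line of \eqref{birkhoff}. The monomials $|z_l|^2z_j$, paired with $\phi_j$, give the second.
\end{proof}

\subsection{Modulation and the outgoing wave}
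As in \cite{GNT,CM}, the implicit function theorem allows us to write any $u$ that is small in $L^2$ as
\[
u=\Phi(z)+\eta,\qquad \langle i\eta,\Phi'(z)w\rangle=0\quad\text{for all }w\in\C^2 .
\]
By conservation of mass this decomposition holds for all times. The orthogonality conditions give $\eta=\J(z)P_c\eta$. Here $\J(z)-1$ is real-linear and gauge equivariant, takes values in the span of $\phi_0,\phi_1$, and is given by pairing with functions of size $O(|z|^2)$ in $\Sigma$. We write $\J_0=\J(z_0,0)$ and $\Phi_0=\Phi(z_0,0)$.

With $N_2=-2\sigma(2\Phi|\eta|^2+\bar\Phi\eta^2)$, equation \eqref{NLS} becomes
\begin{equation}\label{eta}
i\eta_t=H\eta+N'(\Phi)\eta+S-i\Phi'(\dot z-X)+N_2+N(\eta).
\end{equation}
Differentiating the definition of $S$ gives $(H+N'(\Phi))\Phi'w=S'w+i\Phi''(X,w)+i\Phi'X'w$. The operator $H+N'(\Phi)$ is symmetric for $\langle\cdot,\cdot\rangle$. Hence the time derivative of the orthogonality conditions is
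\begin{equation}\label{mod}
\Re\big(i(\dot z-X)\cdot\bar w\big)=\langle\eta,S'w\rangle+\langle N_2+N(\eta),\Phi'w\rangle+\langle i\eta,\Phi''(\dot z-X,w)\rangle .
\end{equation}

We next extract the leading part of $\eta$. Let
\[
\omega_j=\Omega_j(I_0,0),\qquad X^0=-i(\omega_0z_0,\omega_1z_1),\qquad k_0=\sqrt{2\omega_1-\omega_0}.
\]
Functions of $I_0$ are also regarded as functions of $\delta$, through $I_0=\delta^2$.

\begin{lem}\label{lem:Y}
There is $Y=P_cY=\bar z_0z_1^2Y_+(I_0)+z_0|z_1|^2Y_0(I_0)+z_0^3\bar z_1^2Y_-(I_0)$ such that
\begin{equation}\label{Yeq}
iY'X^0=HY+P_c\big[N'(\Phi_0)\J_0Y+S_2\big].
\end{equation}
The functions $Y_0$, $Y_-$ and $Y_+-\sum_\pm B_\pm(I_0)\rho(\pm x)e^{\pm ik_0x}$ belong to $\Sigma$, and everything depends smoothly on $I_0$. At $I_0=0$,
\begin{equation}\label{flux}
B_\pm=2\sigma C_\pm,\qquad \Im(Y_+,G_+)=-4k_*\mathcal C,\qquad \Im(Y_0,G_0)=0 .
\end{equation}
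\end{lem}

\begin{proof}
By equivariance $N'(\Phi_0)\J_0h=I_0A_1(I_0)h+z_0^2A_2(I_0)\bar h$, with complex-linear, exponentially localized operators $A_1,A_2$. So \eqref{Yeq} is a linear system for $Y_+,Y_0,Y_-$. Its diagonal part is $H-\omega$, with $\omega=k_0^2$, $\omega_0$ and $3\omega_0-2\omega_1$ respectively. The last two values are negative. We invert the diagonal part on the range of $P_c$, using the outgoing resolvent for $Y_+$. These resolvents are smooth in $\omega$ between exponentially weighted spaces. The resulting system is triangular at $I_0=0$, so a Neumann series solves it for small $I_0$.

At $I_0=0$, \eqref{birkhoff} gives $Y_+=-\phi_++2\sigma(H-k_*^2-i0)^{-1}(\phi_0\phi_1^2)$, which yields $B_\pm$. Since $G_+=-(H-k_*^2)Y_+$, integration by parts gives
\[
\Im(Y_+,G_+)=\Im\big[Y_+\overline{\partial_xY_+}\big]_{-\infty}^{\infty}=-4k_*\mathcal C .
\]
The same computation gives zero for the decaying function $Y_0$.
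\end{proof}

The remainder $g:=P_c\eta-Y(z)$ satisfies $\eta=\J(Y+g)$ and
\begin{equation}\label{geq}
\begin{aligned}
ig_t&=Hg+P_c\big[N'(\Phi_0)\J_0g+\mathcal R+N(\eta)\big]-iY'(\dot z-X^0),\\
\mathcal R&:=S-S_2-i\Phi'(\dot z-X)+\big(N'(\Phi)\J-N'(\Phi_0)\J_0\big)(Y+g)+N_2 .
\end{aligned}
\end{equation}

\section{Linear estimates and improved local decay}\label{sec:lin}
Let $\mathsf k(t)=t^{-1/2}\jt^{-1}$. For generic $V\in C_c^\infty$, the $L^1\to L^\infty$ estimate of Goldberg-Schlag \cite{GS} and the weighted estimate of Schlag \cite{Sch} give
\begin{equation}\label{schlag}
\|\jx^{-1}e^{-itH}P_ch\|_{L^\infty}\lesssim\mathsf k(t)\|\jx h\|_{L^1},\qquad t>0 .
\end{equation}
We need a version with one derivative, and a version for outgoing data as in \cite{BP,SW1}. Let
\[
\|h\|_{\mathcal Y}=\sup_x\jx^{-4}(|h|+|\partial_xh|),\qquad \|h\|_{\mathcal B}=\int\jx\,|h|\,dx+\int\jx\,d|\partial_xh| ,
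\]
where in the second norm $\partial_xh$ may be a measure. The group $e^{-itH}$ acts on tempered distributions by duality.

\begin{lem}\label{lem:lin}
{\rm(a)} $\|e^{-itH}P_ch\|_{\mathcal Y}\lesssim\mathsf k(t)\|h\|_{\mathcal B}$, with a constant depending only on $V$.

{\rm(b)} If $h=x^n\rho(\pm x)e^{\pm ikx}$ with $n\in\{0,1\}$, then $\|e^{-itH}P_ch\|_{\mathcal Y}\lesssim\mathsf k(t)$, locally uniformly in $k>0$.
\end{lem}

\begin{proof}
(a) If $y=e^{-itH}P_ch$, then $(i\partial_t-H)y_x=V'y$. Duhamel's formula, \eqref{schlag} and $\mathsf k*\mathsf k\lesssim\mathsf k$ bound $P_cy_x$. The discrete part is bounded through $(y_x,\phi_j)=-(y,\partial_x\phi_j)$.

(b) Take the sign $+$. Let $y(t)$ be the free evolution of a smooth Fourier localization of $h$ to $(3k/4,5k/4)$, with cutoff equal to one near $k$. Away from the frequency $k$, the Fourier transform of $h$ agrees with a Schwartz function. Hence $h-y(0)$ is Schwartz. Since $h$ is supported in $x\geq0$, non-stationary phase shows that $y$ and its derivatives are $O((\jt+|x|)^{-M})$ for every $M$ when $x\le kt/2+L+1$. They are $O(\jt(\jt+|x|))$ everywhere. It follows that $\|\rho y\|_{\mathcal Y}\lesssim\jt^{-2}$ and that $h-\rho y(0)$ is Schwartz. Also $(i\partial_t-H)(\rho y)$ is compactly supported in $x$ and rapidly decreasing in $t$. Now apply Duhamel's formula and (a).
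\end{proof}

\section{Cubic terms analysis in the exterior region}\label{sec:ext}
Throughout this section we assume that, on some interval $[0,t_1]$,
\begin{equation}\label{bdry}
|u(t,R(t))|+|u_x(t,R(t))|\le\e^{1/4}\jt^{-6/7}.
\end{equation}
For small $\e$, $\dot R$ obeys the same bound. No decay is assumed for $x>R(t)$.

\begin{prop}\label{prop:ext}
Under \eqref{bdry} there are functions $\D_+$ and $\mathcal E_+$ on $[0,t_1]\times\R$ such that
\[
(i\partial_t-H)\D_+=\mathbf 1_{x>R(t)}N(u)+\mathcal E_+,\qquad \D_+(0)=\mathbf 1_{x>R(0)}u(0),\qquad\|\D_+(t)\|_{L^2}\lesssim\jt,
\]
and
\begin{equation}\label{extbound}
\|\D_+(t)\|_{W^{1,\infty}(|x|< R(t))}+\|\mathcal E_+(t)\|_{\mathcal B}\lesssim\e^{3/4}R(t)^3\,t^{-1/2}\jt^{-3/4}.
\end{equation}
\end{prop}

\subsection{The Weyl function on a rotated half-plane}
In this subsection $u$ and $u_x$ are evaluated at $(t,R(t))$. By \eqref{laxx} and \eqref{laxt}, the function $m(t,k):=(b/a)(t,R(t),k)$ solves
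\begin{equation}\label{ricc}
\begin{aligned}
\dot m&=-i(k^2+k\dot R)m-\big(iu_x+(k+\dot R)u\big)+F,\\
F&:=2i\sigma|u|^2m-\sigma\big((k+\dot R)\bar u-i\bar u_x\big)m^2 .
\end{aligned}
\end{equation}
For $x\ge L$ we have $u(0)=Q_\delta$, and $\beta_0:=-\partial_xQ_\delta/Q_\delta$ satisfies $\partial_x\beta_0=\sigma Q_\delta^2$. Substitution in \eqref{laxx} shows that
\begin{equation}\label{m0}
m(0,k)=\frac{iQ_\delta}{k+i\beta_0}\Big|_{x=R(0)},\qquad\text{where }\beta_0\simeq1,\quad Q_\delta(R(0))\lesssim\e^8 .
\end{equation}
The linear system behind \eqref{ricc} has coefficients that are polynomial in $k$. Solve it with data $(iQ_\delta,k+i\beta_0)$. This extends $m(t,\cdot)$ to $\C$ as a quotient of two entire functions without common zeros. Let
\[
\Pi:=\{\Re k+\Im k\ge0\},\qquad\partial\Pi=\{k=e^{-i\pi/4}r:\ r\in\R\}.
\]
On $\partial\Pi$ we have $-ik^2=-r^2$.

\begin{lem}\label{lem:weyl}
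For $t\le t_1$ the function $m(t,\cdot)$ is analytic and bounded on $\Pi$, and
\begin{equation}\label{Fbounds}
\sup_{k\in\Pi}\jk|F(t,k)|\lesssim\e^{3/4}\jt^{-11/7},\qquad
\sup_{k\in\partial\Pi}\frac{|F(t,k)-F(t,0)|}{|k|}\lesssim\e^{3/4}\jt^{-15/14}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: large $k$.} We claim that $m=iu/k+O_{t_1}(k^{-2})$ as $k\to\infty$ in $\Pi$. For $\Im k\ge0$ this follows from \eqref{laxx}. For $-\pi/4\le\arg k\le0$, choose $\tilde m=\sum_{j=1}^3m_j(t)k^{-j}$, with $m_1=iu$, that solves \eqref{ricc} up to $O(k^{-2})$. The difference $n=m-\tilde m$ satisfies
\[
\dot n=\big(-i(k^2+k\dot R)+O(1)\big)n+O(|k||n|^2+|k|^{-2}),\qquad n(0)=O(k^{-2}).
\]
In this sector $\Im(k^2+k\dot R)\le0$, so Gronwall's inequality proves the claim.

By \eqref{m0}, $m(0,\cdot)$ has no pole in $\Pi$. By the argument principle, $m(t,\cdot)$ has none as long as it stays bounded on $\partial\Pi$.

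\emph{Step 2: bounds on $\partial\Pi$.} We show that
\begin{equation}\label{AB}
M_0(t):=\sup_{\partial\Pi}\jk|m|\lesssim\e^{1/4}\jt^{-5/14},\qquad
M_1(t):=\sup_{\partial\Pi}\frac{|m(t,k)-m(t,0)|}{|k|}\lesssim\e^{1/4}\jt^{1/7}.
\end{equation}
Both quantities are continuous in $t$ by Step 1. We may therefore assume \eqref{AB} with $\e^{1/8}$ in place of $C\e^{1/4}$. Let $\varrho=\e^{1/4}\jt^{-6/7}$. On $\partial\Pi$,
\begin{equation}\label{Fraw}
\jk|F|\lesssim\varrho^2M_0+\varrho M_0^2,\qquad |F(k)-F(0)|\lesssim|k|\big(\varrho^2M_1+\varrho M_0^2+\varrho M_0M_1\big).
\end{equation}
Subtracting from \eqref{ricc} its value at $k=0$ eliminates the term $u_x$. Since $M_0M_1\le1$, the function $n(t,k):=m(t,k)-m(t,0)$ satisfies
\begin{equation}\label{neq}
\dot n=-r^2n-r^2m(t,0)+O(|r|\varrho).
\end{equation}
The term $r^2m(t,0)$ is even in $k$. Hence
\[
|m(t,k)-m(t,-k)|\lesssim\e^8\frac{|r|}{1+r^2}e^{-r^2t}+|r|\int_0^te^{-r^2(t-s)}\varrho(s)\,ds .
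\]
By analyticity in $\Pi$ we have $\pi i\,m(t,0)=\mathrm{p.v.}\int_{\partial\Pi}m(t,k)\,dk/k$. This integral involves only the odd part of $m$, so
\[
|m(t,0)|\lesssim\e^8\jt^{-1/2}+\int_0^t(t-s)^{-1/2}\varrho(s)\,ds\lesssim\e^{1/4}\jt^{-5/14}.
\]
Insert this in \eqref{neq}. Use $|r|e^{-r^2\tau}\lesssim\tau^{-1/2}$, and $\int_0^tr^2e^{-r^2(t-s)}\js^{-p}ds\lesssim\jt^{-p}$ for $0\le p<1$. We obtain $|n|\lesssim\e^{1/4}\jt^{-5/14}$ and
\[
\frac{|n|}{|r|}\lesssim\e^8+\e^{1/4}\int_0^t\big((t-s)^{-1/2}\js^{-5/14}+\js^{-6/7}\big)ds\lesssim\e^{1/4}\jt^{1/7}.
\]
Finally, \eqref{ricc} itself gives
\[
|km|\lesssim\e^8\jt^{-1/2}+\int_0^t(|r|+r^2)e^{-r^2(t-s)}\varrho(s)\,ds\lesssim\e^{1/4}\jt^{-5/14}.
\]
This proves \eqref{AB}. Now \eqref{Fbounds} follows from \eqref{Fraw} and the maximum principle.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ext}}
We start with the free propagator. Let
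\[
\D(t):=e^{it\partial_{xx}}\big(\mathbf 1_{x>R(0)}u(0)\big)-i\int_0^te^{i(t-s)\partial_{xx}}\big(\mathbf 1_{x>R(s)}N(u(s))\big)ds .
\]

\emph{Step 1: representation through $F$.} Put $\widehat\D(t,k)=\int e^{ikx}\D\,dx$ and $\mathcal L(t,k)=\int_{R(t)}^\infty e^{ikx}u\,dx$. Integration by parts gives
\[
\dot{\mathcal L}=-ik^2\mathcal L-e^{ikR}\big(iu_x+(k+\dot R)u\big)-i\int_R^\infty e^{ikx}N(u)\,dx .
\]
By \eqref{ricc}, $e^{ikR}m$ satisfies the same equation with $e^{ikR}F$ in place of the last term. The boundary terms cancel in the difference, and so
\begin{equation}\label{Dhat}
\widehat\D=\big(\mathcal L-e^{ikR}m\big)(t,k)+e^{-ik^2t+ikR(0)}m(0,k)+\int_0^te^{-ik^2(t-s)+ikR(s)}F(s,k)\,ds .
\end{equation}
Pair $\D(t)$ with a test function supported in $x<R(t)$, and use Plancherel's formula. By its definition, $e^{-ikR(t)}\widehat\D$ is bounded for $3\pi/4\le\arg k\le\pi$. So the negative half-axis can be rotated to $\arg k=3\pi/4$. On the new contour the first term of \eqref{Dhat} contributes zero, because after multiplication by $e^{-ikR(t)}$ it is bounded and analytic for $0\le\arg k\le3\pi/4$. In the other terms we rotate the positive half-axis to $\arg k=-\pi/4$, for each $s<t$. We conclude that, for $x<R(t)$,
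\[
\partial_x\D(t,x)=\mathcal K\big(t,R(0)-x\big)[m(0,\cdot)]+\int_0^t\mathcal K\big(t-s,R(s)-x\big)[F(s,\cdot)]\,ds,
\]
where
\[
\mathcal K(\tau,d)[h]:=\frac1{2\pi i}\int_{\partial\Pi}e^{-ik^2\tau+ikd}\,k\,h(k)\,dk .
\]

\emph{Step 2: bounds.} Let $-R(t)-1\le x<R(t)$. The arguments of $\mathcal K$ then satisfy $-\sqrt\tau\le d\le3R(t)$. If $d>0$, shift the contour by $d/2\tau$, which keeps it inside $\Pi$. If $d\le0$, do not shift it. In both cases $|\mathcal K|\lesssim\tau^{-1/2}\sup_\Pi|kh|$.

When $\tau\ge R(t)^2$ we use instead that $\int_{\partial\Pi}e^{-ik^2\tau}k\,dk=0$. This allows us to replace $e^{ikd}h(k)$ by $e^{ikd}h(k)-h(0)$. Combined with the first bound for $\tau<R(t)^2$, it gives
\[
|\mathcal K|\lesssim R(t)^2\tau^{-3/2}\Big(\sup_\Pi\jk|h|+\sup_{\partial\Pi}\frac{|h(k)-h(0)|}{|k|}\Big).
\]
By \eqref{m0} and \eqref{Fbounds},
\begin{equation}\label{Dx}
\begin{aligned}
|\partial_x\D|&\lesssim R(t)^2\Big(\e^8\mathsf k(t)+\e^{3/4}\int_0^t\min\Big\{\frac{\js^{-11/7}}{(t-s)^{1/2}},\frac{\js^{-15/14}}{(t-s)^{3/2}}\Big\}ds\Big)\\
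&\lesssim\e^{3/4}R(t)^2t^{-1/2}\jt^{-3/4}.
\end{aligned}
\end{equation}
For the last inequality, split the integral at $t-s=\sqrt t$.

\emph{Step 3: passing to $H$.} Only the derivative of $\D$ decays this fast, because $-\partial_{xx}$ has a zero-energy resonance. We remove the slowly decaying constant by an odd reflection. Let
\[
\D^o(x)=(\varpi*\D)(x)-(\varpi*\D)(-x),\qquad \D_+:=\D-\varpi*\D+\rho\,\D^o .
\]
The mollified source is supported where $\rho=1$, and its mirror image where $\rho=0$. The same is true of the data. Since $V\rho=0$, the function $\D_+$ has the required data and solves the required equation with
\[
\mathcal E_+=-V(\D-\varpi*\D)+2\rho'\partial_x\D^o+\rho''\D^o .
\]
The left side of \eqref{extbound} is bounded by $CR(t)$ times the supremum of $|\partial_x\D|$ over $(-R(t)-1,R(t))$. So \eqref{Dx} gives \eqref{extbound}. The $L^2$ bound follows from the definition of $\D$. \qed

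\section{Radiation damping}\label{sec:damp}
We use the time-dependent norm
\[
\|h\|_t:=\sup_{|x|\le R(t)}\jx^{-4}(|h|+|\partial_xh|)+\|e^{-\kappa|x|}h\|_{H^1(|x|>R(t))},
\]
which controls $\|e^{-\kappa|x|}h\|_{H^1}$. For $h=g$ or $h=\eta$ the second term is always $O(T^{-3})$, because $u$ is bounded in $H^1$. With a large constant $C_1=C_1(\delta,f)$, we make the a priori assumptions
\begin{equation}\label{boot}
\|g\|_t\le\e^{2/3}\jt^{-9/8},\qquad C_1^{-1}\le TI_1\le C_1,\qquad |I_0-\delta^2|\le\delta^2/2 .
\end{equation}
For $t\le1$ the local theory in $H^2$ gives $\|g\|_t\lesssim\e$. Since $\ell_\delta(f)\neq0$, all three inequalities are strict at $t=0$. From \eqref{boot} and \eqref{mod},
\begin{equation}\label{conseq}
\|\eta\|_t\lesssim T^{-1}+\|g\|_t,\qquad|\dot z-X|\lesssim|z_1|\|\eta\|_t+\|\eta\|_t^2\lesssim\e^{3/4}\jt^{-9/8}.
\end{equation}

\subsection{Estimate of the radiation}
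At $x=\pm R(t)$ we have $|u|+|u_x|\lesssim R^4(T^{-1}+\|g\|_t)$. Since $\frac18+\frac67<1$, this implies \eqref{bdry} on both sides for small $\e$. Let $\D_\pm$ and $\mathcal E_\pm$ be given by Proposition \ref{prop:ext}, and set $\tilde g=g-P_c(\D_++\D_-)$. By \eqref{geq},
\begin{align*}
(i\partial_t-H)\tilde g&=P_c\big[N'(\Phi_0)\J_0g+\widetilde{\mathcal R}-\mathcal E_+-\mathcal E_-\big]-iY'(\dot z-X^0),\\
\widetilde{\mathcal R}&:=\mathcal R+\mathbf 1_{|x|<R}N(\eta)+\mathbf 1_{|x|>R}\big(N(\eta)-N(u)\big).
\end{align*}
Every term of $\mathcal R$ and of $N(\eta)-N(u)$ contains an exponentially localized factor. Hence
\[
\|\widetilde{\mathcal R}\|_{\mathcal B}\lesssim|z_1|^3+|z_1|\|\eta\|_t+\|\eta\|_t^2+R^{14}\|\eta\|_t^3+T^{-3}\lesssim\e^{3/4}\jt^{-9/8}.
\]
By Lemma \ref{lem:Y}, $Y'(\dot z-X^0)$ is a combination of functions in $\Sigma$ and of functions as in Lemma \ref{lem:lin}(b). The coefficients are $O(|z_1|^3+|z_1||\dot z-X|)=O(\e^{3/4}\jt^{-9/8})$. The datum $\tilde g(0)$ is the sum of $-Y(z(0))$ and a function of size $O(\e)$ in $\mathcal B$. Finally $\|N'(\Phi_0)\J_0g\|_{\mathcal B}\le C_V\delta^2\|g\|_t$, where $C_V$ depends only on $V$.

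Lemma \ref{lem:lin} and \eqref{extbound} now give, for $t\ge1$,
\[
\|g\|_t\le C\e^{7/10}\jt^{-9/8}+C_V\delta^2\int_0^t\mathsf k(t-s)\|g\|_s\,ds\le\tfrac12\e^{2/3}\jt^{-9/8},
\]
provided first $\delta_0$ and then $\e_0$ are small. This improves the first bound in \eqref{boot}.

\subsection{The discrete modes}
Let $\theta=\arg(z_1/z_0)$ and
\[
e_1(t):=\e^{1/3}\jt^{-9/8},\qquad e_2(t):=\e^{1/3}(\e^2T)^{-1/8}.
\]
Insert $\eta=\J(Y+g)$ in \eqref{mod} and keep the terms of lowest order in $z_1$. By gauge invariance,
\begin{align*}
\dot z_1/z_1&=-i\Omega_1+I_1\,p_1(I_0,\theta)+O\big(T^{-3/2}+\|g\|_t+T^{1/2}\|g\|_t^2\big),\\
\dot z_0/z_0&=-i\Omega_0+I_1^2\,p_0(I_0,\theta)+O\big(T^{-5/2}+T^{-1}\|g\|_t+\|g\|_t^2\big).
\end{align*}
The two errors are $O(e_1)$ and $O(e_1/\jt)$ respectively. The $p_j$ are trigonometric polynomials in $\theta$, smooth in $I_0>0$. The function $p_1$ comes from $\langle\J_0Y,S_2'w\rangle$, so $p_1=O(I_0)$. The function $p_0$ comes from the same term and from $N_2$.

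Let $[p_j]$ denote the mean in $\theta$, and set $\Gamma=-2\Re[p_1]$ and $\widetilde\Gamma=2I_0\Re[p_0]$. To compute these, take $w=(0,iz_1)$ and $w=(iz_0,0)$ in \eqref{mod}. The left sides are $\dot I_1/2$ and $\dot I_0/2$. In $S_2'w$ the monomial $\bar z_0z_1^2$ is multiplied by $2i$ and $-i$ respectively, and $z_0|z_1|^2$ by $0$ and $i$. The contributions of $G_-$, $\J_0-1$ and $N_2$ are $O(I_0^2I_1^2)$. Hence \eqref{flux} gives
\begin{equation}\label{Gammas}
\Gamma=16k_*\mathcal CI_0+O(I_0^2),\qquad\widetilde\Gamma=8k_*\mathcal CI_0+O(I_0^2).
\end{equation}

We now average. Let $\mathcal P_j$ be the mean-zero primitive in $\theta$ of $(p_j-[p_j])/(\omega_1-\omega_0)$, and put $\zeta_1=z_1e^{I_1\mathcal P_1}$ and $\zeta_0=z_0e^{I_1^2\mathcal P_0}$. Since $\dot\theta=-(\omega_1-\omega_0)+O(T^{-1}+e_1)$,
\begin{equation}\label{averaged}
\dot\zeta_1/\zeta_1=-i\Omega_1+I_1[p_1]+O(e_1),\qquad\dot\zeta_0/\zeta_0=-i\Omega_0+I_1^2[p_0]+O(e_1/\jt).
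\end{equation}
In particular
\[
\frac d{dt}|\zeta_0|^2=\widetilde\Gamma I_1^2+O(e_1/\jt),\qquad \frac d{dt}|\zeta_1|^{-2}=\Gamma+O(Te_1).
\]
We have $\int_0^tTe_1\,ds\lesssim Te_2$. Therefore
\begin{equation}\label{integrated}
I_0(t)=\delta^2+O(\e^{1/3}),\qquad\frac1{I_1(t)}=\frac1{I_1(0)}+\int_0^t\Gamma(I_0(s))\,ds+O(Te_2).
\end{equation}
This improves the remaining bounds in \eqref{boot}. By continuity, \eqref{boot} holds for all $t\geq0$.

\subsection{Proof of Theorem \ref{thm1}}
By \eqref{averaged}, $I_0(t)=\delta_\infty^2+O(T^{-1}+e_1)$ for some $\delta_\infty$. From now on all coefficients are evaluated at $(I_0,I_1)=(\delta_\infty^2,0)$. Let $t_0=1/(\Gamma I_1(0))$. Then \eqref{integrated} gives the first formula below, and integrating $\frac d{dt}|\zeta_0|^2$ from $t$ to $\infty$ gives the second:
\[
I_1=\frac{1+O(e_2)}{\Gamma(t+t_0)},\qquad I_0-\delta_\infty^2=-\frac{\widetilde\Gamma}{\Gamma}I_1+O(e_1+e_2/T).
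\]
With \eqref{conseq} this proves \eqref{damping}. Next, by \eqref{averaged},
\begin{gather*}
\frac d{dt}\arg(\bar\zeta_0\zeta_1^2)=-k_0^2+\frac\gamma{t+t_0}+O(e_1+e_2/T),\\
\gamma:=-\frac1\Gamma\Big[\Big(\partial_{I_1}-\frac{\widetilde\Gamma}\Gamma\partial_{I_0}\Big)(2\Omega_1-\Omega_0)-2\Im[p_1]\Big].
\end{gather*}
By \eqref{birkhoff} and \eqref{Gammas}, the square bracket equals $-\sigma D+O(\delta_\infty^2)$. The error has integral $O(e_2)$ over $(t,\infty)$. Thus, for some real $\theta_*$,
\[
\bar z_0z_1^2=\frac{\delta_\infty e^{i\theta_*}}\Gamma(t+t_0)^{-1+i\gamma}e^{-ik_0^2t}\big(1+O(e_2)\big).
\]
For $R-1\le\pm x\le R$ we have $u=\bar z_0z_1^2Y_++g+O(T^{-3})$ in $C^1$. This gives \eqref{outgoing} with $c_\pm:=2k_0|B_\pm|\delta_\infty/\Gamma$, because
\[
\frac{e_2}T+\frac RT\Big(\frac1T+e_1\Big)+R^4\|g\|_t\lesssim\e^{1/5}\jt^{-17/16}.
\]
The expansions \eqref{constants} follow from \eqref{flux} and \eqref{Gammas}. \qed

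\section{Asymptotics of the transmission coefficient}\label{sec:trans}
From now on $\sigma=1$ and $c=c_+$. The constants, and the function $\fa$, are evaluated at $\delta_\infty$. Let $r(t)=\e^{1/5}\jt^{-17/16}$. By \eqref{laxx}, $\partial_x|\psi|^2=2\Im k\,|b|^2\ge0$, so
\begin{equation}\label{unit}
|\psi(t,x,k)|\le1\qquad\text{for }\Im k\ge0,\ x\ge L .
\end{equation}
Write $a(t,k)$ and $b(t,k)$ for the values at $x=R(t)$. They satisfy $(b,a)(0,k)=(0,1)+O(\e)$ and
\begin{equation}\label{tODE}
\dot b=(-i\Lambda+i|u|^2)b+qa,\qquad\dot a=-q^*b-i|u|^2a,
\end{equation}
where $\Lambda=k^2+k\dot R$, $q=-iu_x-(k+\dot R)u$ and $q^*=i\bar u_x-(k+\dot R)\bar u$.

\begin{prop}\label{prop:W}
For $\Im k\ge0$, $k\neq-k_0$, the limit $W(k)=\lim_{t\to\infty}a(t,k)$ exists locally uniformly, and
\begin{equation}\label{Wmodel}
\big|W(k)-\fa\big(2k_0t_0(k+k_0)\big)\big|\lesssim\e^{1/5}
\end{equation}
uniformly in $k$. For real $k\ne-k_0$, the function $b(t,k)e^{ik^2t+ikR(t)}$ also converges.
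\end{prop}

\begin{proof}
\emph{Step 1: convergence.} Let $\xi=k+k_0$ and $w=u-\uo$. For $|k|\ge1$ define
\[
w^k(t)=\int\varpi(y)\,w\big(t,R(t)-y/|k|\big)\,dy .
\]
On $[R-1,R]$ we have $|w|+|w_x|+|w_t-iw_{xx}|\lesssim r$, by \eqref{outgoing} and \eqref{NLS}. Hence $|w(t,R)-w^k|\lesssim r/|k|$ and $|\dot w^k|\lesssim|k|r$. Put
\[
h(t,k):=-\frac i\xi\,\overline{\uo}(t,R(t))-\mathbf 1_{|k|\ge1}\frac ik\,\overline{w^k}(t).
\]
Differentiation gives
\[
\dot h-i\Lambda h-q^*=O\big(r+|\xi|^{-1}T^{-2}\big),\qquad|h|\lesssim\frac1{|\xi|T}+\frac r{\jk},\qquad|q|\lesssim\jk(T^{-1}+r).
\]
By \eqref{tODE} and \eqref{unit},
\[
\frac d{dt}(a+hb)=(\dot h-i\Lambda h-q^*)b+O\big(|hq|+(1+|h|)|u|^2\big).
\]
The right side is integrable in time. So $W$ exists and
\begin{equation}\label{tail}
|W(k)-a(t,k)|\lesssim\frac1{|\xi|T}+\e^{1/5}\jt^{-1/16}.
\end{equation}
For real $k$ the same computation applies to $e^{ik^2t+ikR}(b-\bar ha)$.

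\emph{Step 2: comparison with the model.} Let $\lambda=2k_0t_0\xi$. If $|\xi|\ge\e$, both terms in \eqref{Wmodel} are $1+O(\e^{1/5})$, by \eqref{tail} at $t=0$ and Lemma \ref{lem:model}(a).

Let $|\xi|<\e$, and set $\beta=b\,e^{-i\arg\uo(t,R(t))}$. By \eqref{outgoing} and \eqref{unit}, the system \eqref{tODE} becomes
\[
\dot\beta=i\Big(2k_0\xi-\frac\gamma{t+t_0}\Big)\beta+\frac c{t+t_0}a,\qquad\dot a=-\frac c{t+t_0}\beta,
\]
up to errors $O(|\xi|^2+|\xi|T^{-1}+r)$. In the variable $\tau=1+t/t_0$ this is the system \eqref{modelODE}, whose propagator is a contraction. Up to the time $t=|\xi|^{-3/2}$ the errors integrate to $O(|\xi|^{1/2}+\e^{1/5})$. After that time, both $a$ and the corresponding component of the model solution vary by $O(|\xi|^{1/2}+\e^{1/5})$. This follows from \eqref{tail} and Lemma \ref{lem:model}(a).
\end{proof}

All zeros of $W$ satisfy $|k+k_0|\lesssim\e^2$, by \eqref{tail}. We call $-2\Re k$ the \emph{velocity} of a zero $k$.

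\begin{lem}\label{lem:zeros}
Let $\e$ be small, and consider the cases of Theorem \ref{thm2} for $\fa_+$.
\begin{itemize}
\item[(i)] $W$ has a zero with $\Im k\simeq\e^2$.
\item[(ii)] $W$ has no real zero, and $|W|\gtrsim1$ near infinity and on a sequence of semicircles shrinking to $-k_0$. Apart from finitely many, its zeros form a sequence of simple zeros $k_j=-v_j/2+i\mu_j$. The $v_j$ are distinct and \eqref{geometric} holds.
\item[(iii)] $|W|\gtrsim1$ on the closed upper half-plane minus $\{-k_0\}$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:model}(a) and (b), the hypotheses of each case are open conditions on $(c,\gamma)$. So they persist, with uniform constants, when $\delta$ is replaced by $\delta_\infty$. Case (i) follows from \eqref{Wmodel} and Rouch\'e's theorem. In case (iii) one term of \eqref{small} dominates near $\lambda=0$, so $|\fa|\gtrsim1$ everywhere.

In case (ii), use the variable $\log(-i\lambda)$, which ranges over the strip $|\Im|\le\pi/2$. After division by $(-i\lambda)^{\alpha_-}$, whose modulus is bounded above and below, the main term in \eqref{small} is periodic with period $\pi/\nu$. It has one simple zero per period, on the line $\Im=-\vartheta$. Surround these zeros by discs of a small fixed radius. Outside the discs the main term is bounded below.

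Hence there is $\lambda_*>0$, independent of $\e$, with the following property. In the region $|\lambda|\le\lambda_*$, the function $W$ has exactly one simple zero in each disc, and $|W|\gtrsim1$ outside the discs. The centers of the discs are $\lambda=\mathrm{const}\cdot e^{-\pi j/\nu}(\sin\vartheta+i\cos\vartheta)$, with a positive constant. Since $\sin\vartheta\cos\vartheta\neq0$, the velocities are distinct and \eqref{geometric} holds. In the region $|\lambda|\ge\lambda_*$, $W$ is bounded below on the real axis and near infinity. So it has finitely many zeros there.
\end{proof}

\section{Solitons and the proof of Theorem \ref{thm2}}\label{sec:sol}

\subsection{Proof of (i)}
By Lemma \ref{lem:zeros} and Hurwitz's theorem, for all large $t$ the function $a(t,\cdot)$ has a zero $k$ with $\Im k\simeq\e^2$. The vector $\Psi=e^{ikx/2}\psi$ belongs to $L^2(R,\infty)$, and $\Psi_2(R)=0$. By \eqref{laxx},
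\[
\partial_x\big(|\Psi_1|^2-|\Psi_2|^2\big)=\Im k\,|\Psi|^2-4\Re(u\Psi_2\overline{\Psi_1}).
\]
Integrating over $(R,\infty)$ gives $\Im k\le2\|u(t)\|_{L^\infty(x\ge R)}$. \qed

\subsection{Local limits are reflectionless}
We now assume that we are in case (ii) or (iii), and we fix $\e$. For $x\ge R(t)$ let $\mathcal T(t,x,k)$ be the transfer matrix from $R(t)$ to $x$ of the system
\[
\partial_x\chi_1=-u\chi_2,\qquad\partial_x\chi_2=ik\chi_2+\bar u\chi_1 .
\]
It is a contraction for $\Im k\ge0$. Let $\chi=\mathcal T(1,0)^T$. The vector $e^{ik(x-R)}\psi$ solves the same system, and
\begin{equation}\label{wronsk}
|\chi|\le1,\qquad|\psi|\le1,\qquad\det(\chi,\psi)=a(t,k).
\end{equation}

Take $t_n\to\infty$ and $x_n\ge R(t_n)$ with $x_n/t_n\to v\in[0,\infty]$. Along a subsequence, $\chi(t_n,x_n,\cdot)$ and $\psi(t_n,x_n,\cdot)$ converge to bounded analytic functions $\chi_\infty$ and $\psi_\infty$. The convergence is locally uniform for $\Im k>0$, and weak-$*$ for the boundary values. We have $\det(\chi_\infty,\psi_\infty)=W$. Let
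\[
P(k):=W(k)^{-1}\,\psi_\infty\,(-\chi_{\infty,2},\ \chi_{\infty,1})
\]
be the projection onto $\psi_\infty$ along $\chi_\infty$. The Volterra equations and the uniform $H^1$ bound on $u$ give, as $k\to i\infty$,
\begin{equation}\label{Pinfty}
P(k)\to\operatorname{diag}(0,1),\qquad kP_{12}(k)\to i\lim_nu(t_n,x_n).
\end{equation}

\begin{lem}\label{lem:refl}
For almost every real $k$, the matrix $P(k)$ is Hermitian.
\end{lem}

\begin{proof}
For $y\in\C^2$ write $y^\perp=(-\bar y_2,\bar y_1)^T$. For real $k$ the matrix $\mathcal T$ is unitary, and $|\chi|=|\psi|=1$. At $(t_n,x_n)$ we therefore have
\[
\psi=a\chi^\perp+b_ne^{-i\Theta_n}\chi,\qquad\chi=-a\psi^\perp+\bar b_ne^{i\Theta_n}\psi,\qquad\Theta_n:=kx_n+k^2t_n .
\]
Here $a=a(t_n,k)$ and $b_n=b(t_n,k)e^{ik^2t_n+ikR(t_n)}$. Both converge boundedly almost everywhere, by Proposition \ref{prop:W}.

Let $\varphi\in C_c^\infty((-v/2,\infty))$. On its support $\partial_k\Theta_n\gtrsim t_n+x_n$. By non-stationary phase, the distance in $L^2$ from $(k+i)\varphi e^{i\Theta_n}$ to the Hardy space $H^2(\C_+)$ tends to zero. The functions $\psi/(k+i)$ are bounded in $H^2(\C_+)$, and a product of two $H^2$ functions has integral zero. Thus $\int\varphi e^{i\Theta_n}\psi\,dk\to0$. By density, $\bar b_ne^{i\Theta_n}\psi\rightharpoonup0$ on $(-v/2,\infty)$, and so $\chi_\infty=-W\psi_\infty^\perp$ there. In the same way $\psi_\infty=W\chi_\infty^\perp$ on $(-\infty,-v/2)$. In both cases $\chi_\infty$ and $\psi_\infty$ are orthogonal.
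\end{proof}

\begin{lem}\label{lem:poles}
Let $k_1$ be a zero of $W$, with velocity $v_1$. If $v\neq v_1$, then $P$ is analytic at $k_1$. If $k_1$ is simple, there is a curve $x_1(t)=v_1t+o(t)$ such that, for $x_n=x_1(t_n)$, the residue of $P$ at $k_1$ is bounded below independently of the sequence $t_n$.
\end{lem}

\begin{proof}
For $k$ near $k_1$ and for large $t$, say $t\ge t_*$, we have $\Re(i\Lambda)\ge\mathrm{const}>0$ and $q,q^*,u=O(1/t)$. Solving backward from $t=\infty$, we find a solution $y=O(1/t)$, analytic in $k$, of
\[
\dot y=i\Lambda y-q^*-2i|u|^2y-qy^2 .
\]
By \eqref{tODE}, $\frac d{dt}(a-yb)=-(i|u|^2+qy)(a-yb)$. The coefficient is integrable, so $a-yb$ equals $W$ times an analytic function.

Write $\equiv$ for equality modulo $W$ of germs at $k_1$. This relation is preserved under locally uniform limits. We have $a\equiv yb$. Inserting this in the equation for $b$ gives
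\[
b(t,k)\equiv b(t_*,k)\exp\int_{t_*}^t(-i\Lambda+i|u|^2+qy)\,ds=:\tilde b(t,k).
\]
Here $b(t_*,k_1)\ne0$, because $\psi$ never vanishes. Applying $\mathcal T$ we obtain
\begin{equation}\label{cong}
\psi(t,x,k)\equiv Z\cdot\big(\chi(t,x,k)+o(1)\big),\qquad Z:=\tilde b\,e^{-ik(x-R)},\qquad|Z|=e^{\Im k\,(x+2t\Re k)+o(t)} .
\end{equation}
If $v<v_1$, then $Z\to0$ uniformly near $k_1$, so $\psi_\infty\equiv0$. If $v>v_1$, then $1/Z\to0$, so $\chi_\infty\equiv0$. In both cases $P$ has no pole at $k_1$.

Now let $k_1$ be simple, and define $x_1(t)$ by $|Z(t,x_1(t),k_1)|=1$. At this point \eqref{cong} gives $|\psi|=|\chi|+o(1)$. Differentiate \eqref{wronsk} in $k$ and use Cauchy's estimates. This yields $|\partial_ka(t,k_1)|\le(|\chi|+|\psi|)/\Im k_1$. The left side tends to $|W'(k_1)|>0$. Hence $|\chi_\infty(k_1)|$ and $|\psi_\infty(k_1)|$ are both bounded below.
\end{proof}

\subsection{Proof of (ii) and (iii)}
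By Lemma \ref{lem:zeros}, $P$ is bounded near infinity and near every real point other than $-k_0$. By Lemma \ref{lem:refl} and the reflection principle, the formula $P(k)=P(\bar k)^*$ extends $P$ meromorphically to $\C\setminus\{-k_0\}$. By Lemma \ref{lem:poles}, its only possible poles are the zeros of $W$ with velocity $v$ and their conjugates. These are finite in number. Moreover $P$ is uniformly bounded on a sequence of circles shrinking to $-k_0$. The maximum principle shows that the singularity at $-k_0$ is removable. Therefore \emph{$P$ is a rational function}.

In case (iii) there are no poles, so $P$ is constant. By \eqref{Pinfty}, $u(t_n,x_n)\to0$. Since the sequence was arbitrary, $\|u(t)\|_{L^\infty(x\ge R(t))}\to0$, and the same holds on the left. On $|x|\le R(t)$ we have $|u-\Phi(z_0,0)|\lesssim|z_1|+R^4\|\eta\|_t\to0$. This proves (iii).

In case (ii), for large $j$ the point $k_j$ is the only zero with velocity $v_j$. Let $x_j(t)$ be the curve of Lemma \ref{lem:poles}, and let $t_n\to\infty$. Along a subsequence, $u(t_n,x_j(t_n)+y)$ converges locally uniformly to $e^{iv_jy/2}U(y)$, with $U\in H^1$. The vectors $\chi$ and $\psi$ then converge at every point $x_j(t_n)+y$, and define projections $P(y,k)$. In the variable $\tilde k=k+v_j/2$, the matrix $(\tilde k^2+\mu_j^2)P$ is a polynomial. By \eqref{Pinfty},
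\[
P_{12}=e^{iv_jy/2}\,\frac{f_1\tilde k+f_0}{\tilde k^2+\mu_j^2},\qquad P_{11}=\frac{g_1\tilde k+g_0}{\tilde k^2+\mu_j^2},
\]
with coefficients depending on $y$. The identity $P_{11}(1-P_{11})=P_{12}P_{21}$ gives $g_1=0$ and $g_0=|f_1|^2$. The equations for $\chi$ and $\psi$ give
\[
\partial_yP_{12}=-ikP_{12}-e^{iv_jy/2}U\,(1-2P_{11}).
\]
Comparing powers of $\tilde k$, we find
\[
f_1=iU,\qquad f_0=-U',\qquad U''=\mu_j^2U-2|U|^2U .
\]
By Lemma \ref{lem:poles}, $|U(0)|+|U'(0)|$ is bounded below. Since $U\in H^1$, it follows that $U=e^{i\theta}\mu_j\sech(\mu_j(y-y_0))$, with $y_0$ bounded independently of the sequence. Every sequence $t_n\to\infty$ has such a subsequence. So \eqref{solitons} holds after a bounded correction of $x_j(t)$ and a choice of $\theta_j(t)$. \qed

\appendix
\section{The model problem}
For $\Im\lambda\ge0$, $\lambda\neq0$ and $\tau\geq1$, consider
\begin{equation}\label{modelODE}
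\beta'=i\Big(\lambda-\frac\gamma\tau\Big)\beta+\frac c\tau a,\qquad a'=-\frac c\tau\beta,\qquad(\beta,a)(1)=(0,1).
\end{equation}

\begin{lem}\label{lem:model}
The following statements hold, the first two locally uniformly in $(c,\gamma)$.
\begin{itemize}
\item[(a)] $|\fa(\lambda)-a(\tau)|\lesssim(|\lambda|\tau)^{-1}$ for $|\lambda|\tau\ge1$. In particular $\fa(\lambda)=1+O(1/\lambda)$ at infinity.
\item[(b)] There are $A_\pm\neq0$ with $|A_-/A_+|=e^{2\nu\vartheta}$ such that
\begin{equation}\label{small}
\fa(\lambda)=A_+(-i\lambda)^{\alpha_+}+A_-(-i\lambda)^{\alpha_-}+O(\lambda),\qquad\lambda\to0 .
\end{equation}
If $|\vartheta|<\pi/2$, then $\fa$ has infinitely many zeros with $\Im\lambda>0$.
\item[(c)] If $c\ge3|\gamma|+2$, then $|\vartheta|<\pi/2$ and $\fa$ has no real zero.
\item[(d)] If $c\ge1$ and $|\gamma|>16c^2$, then $|\vartheta|>\pi/2$ and $\fa$ has no zero with $\Im\lambda\ge0$.
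\end{itemize}
\end{lem}

\begin{proof}
(a) Let $n(\tau)=\fa(\lambda\tau)$ and $p=-\tau n'/c$. Kummer's equation is equivalent to
\[
(\tau\partial_\tau)^2n+i(\lambda\tau-\gamma)\tau n'+c^2n=0 .
\]
This says that $p\beta+na$ is constant, so it equals $\fa(\lambda)$. The expansion of $\mathrm U$ at infinity \cite[\S13.7]{DLMF} gives $|n-1|+|p|\lesssim(|\lambda|\tau)^{-1}$.

(b) This is the connection formula \cite[\S13.2]{DLMF}, with $A_\pm=\boldsymbol\Gamma(\mp2i\nu)/\boldsymbol\Gamma(\alpha_\mp)$. Here $\boldsymbol\Gamma$ is Euler's function, and $|\boldsymbol\Gamma(iy)|^2=\pi/(y\sinh\pi y)$. The main term has a geometric sequence of zeros on the ray $\arg(-i\lambda)=-\vartheta$, and Rouch\'e's theorem applies.

Before turning to (c) and (d), we record the consequences of a real zero $\lambda$. Put $\mathsf n=|a|^2$ and $\mathsf s=\beta\bar a$. Then $|\beta|^2+|a|^2=1$, $|\mathsf s|\le\frac12$, and
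\begin{equation}\label{bloch}
\tau\mathsf n'=-2c\Re\mathsf s,\qquad\tau\mathsf s'=i(\lambda\tau-\gamma)\mathsf s+c(2\mathsf n-1).
\end{equation}
The function $\mathsf h=2c\Im\mathsf s+(\lambda\tau-\gamma)\mathsf n$ satisfies $\mathsf h'=\lambda\mathsf n$ and $\mathsf h(1)=\lambda-\gamma$. By (a), $a=O(1/\tau)$, so $\mathsf h(\infty)=0$. Setting $\tau_*=\gamma/\lambda$, we obtain
\begin{equation}\label{sumrule}
\tau_*=1+\int_1^\infty\mathsf n,\qquad\int_1^{\tau_*}(1-\mathsf n)=\int_{\tau_*}^\infty\mathsf n=-\frac{\mathsf h(\tau_*)}\lambda\le\frac{c\tau_*}{|\gamma|}.
\end{equation}

(c) For $y\ge2$ the derivative of $\log(y\sinh\pi y)$ is less than $4$. Hence $|\vartheta|\le|\gamma|/\nu<1/3$. Suppose there is a real zero. Integrate the real part of the second equation in \eqref{bloch} over $[1,4\tau_*]$, where $|\lambda\tau-\gamma|\le3|\gamma|$. This gives
\[
c\,\Big|\int_1^{4\tau_*}(2\mathsf n-1)\Big|\le4\tau_*\big(1+\tfrac32|\gamma|\big)\le2c\tau_* .
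\]
Thus $1+\int_1^\infty\mathsf n\ge\tau_*+\frac12$, which contradicts \eqref{sumrule}.

(d) Keep $\gamma$ fixed and let the first parameter $c'$ run over $(0,c]$. Then $y:=\nu-|\gamma|/2\le c'^2/|\gamma|<1/16$ and $2\nu-y\geq16$. Therefore
\[
e^{4\nu|\vartheta|}=\frac{(2\nu-y)\sinh\pi(2\nu-y)}{y\sinh\pi y}\ge4e^{2\pi\nu}.
\]
So $|\vartheta|>\pi/2$, and one term of \eqref{small} is at least twice as large as the other throughout the half-plane. The coefficient of the larger term tends to $1$ as $c'\to0$.

Suppose there is a real zero. Extend $\mathsf n$ by $1$ for $\tau<1$, and let $l=4c'\tau_*/|\gamma|\le\tau_*/2$. By \eqref{sumrule} and $|\mathsf n'|\le c'/\tau$,
\[
\frac l2\le\int_0^l\big(\mathsf n(\tau_*-s)-\mathsf n(\tau_*+s)\big)ds\le\frac{2c'l^2}{\tau_*}=\frac{8c'^2}{|\gamma|}\,l<\frac l2,
\]
which is absurd. Thus, as $c'$ varies in $[0,c]$, no zero can cross the real axis or approach $0$ or $\infty$. Since $\fa\equiv1$ for $c'=0$, there are no zeros.
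\end{proof}

\section{Examples and the proof of Theorem \ref{thm3}}
The constants in \eqref{constants} are locally uniform in $V$. If $\delta<1/A$ and $|D|<\delta/A$ with $A$ large, then $c_\pm\ge3|\gamma|+2$. If also $|D|>A\delta^2$, then $\gamma\neq0$, which is equivalent to $\vartheta_\pm\ne0$. If $|D|>16k_*$, then $c_\pm\geq1$ and $|\gamma|>16c_\pm^2$ for small $\delta$. So (a) and (b) follow from Lemma \ref{lem:model}. It remains to construct the potentials.

\subsection{A double well}
In this appendix $a,b,\alpha$ are real parameters. Consider the potential consisting of two point masses of weight $-\alpha$ at $x=\pm1$, with $\alpha>1$. It is generic, since the even and odd zero-energy solutions have slopes $-\alpha$ and $1-\alpha$ for $x>1$. It has exactly two eigenvalues $-a^2<-b^2$, given by
\[
a(1+\tanh a)=\alpha=b(1+\coth b).
\]
We use $b$ as the parameter. On $(0,1)$ the eigenfunctions are $f_0=\cosh ax/\cosh a$ and $f_1=\sinh bx/\sinh b$. For $x>1$ they are $e^{-a(x-1)}$ and $e^{-b(x-1)}$. On $(0,1)$,
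\[
\sech a\le f_0\le1,\qquad \frac{b}{\sinh b}\,x\le f_1\le x .
\]
With integrals over $(0,\infty)$ and $n_j=\int f_j^2$,
\begin{gather*}
2D=\frac{\int f_0^4}{n_0^2}-\frac{8\int f_0^2f_1^2}{n_0n_1}+\frac{4\int f_1^4}{n_1^2},\qquad \int f_0^4\le n_0-\frac1{4a},\\
n_0=\frac{\sech^2a}2+\frac{\alpha}{2a^2},\qquad n_1=\frac\alpha{2b^2}-\frac1{2\sinh^2b}.
\end{gather*}
For an even potential $C_+=C_-$. Condition (H3) then holds if $\phi_0\phi_1^2$ is not orthogonal to the even solution of energy $k_*^2$. Here $k_*^2=a^2-2b^2$, and the relevant integral is a nonzero multiple of
\[
\mathcal F:=\int_0^1f_0f_1^2\cos(k_*x)\,dx+\frac{(a+2b-\alpha)\cos k_*-k_*\sin k_*}{2(a+b)^2}.
\]

\emph{The range $0<b\le1/8$.} Here $1+b<\alpha<1.131$, $0.63<a<0.71$ and $0.6<k_*<0.71$. Hence
\[
\mathcal F\le\int_0^1x^2(1-0.17x^2)\,dx-\frac{0.165\cdot0.75+0.338}{2\,(0.835)^2}<0.30-0.33<0 .
\]
As $b\to0$ we have $n_1\to\infty$, so $D$ tends to a positive limit. At $b=1/8$ we have
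\[
0.70<a<0.71,\quad n_0<1.48,\quad4.32<n_1<4.34,\quad\int f_1^4\le2.2,\quad\int f_0^2f_1^2\ge0.8 .
\]
Therefore
\[
2n_0D\le1-\frac{0.35}{1.48}-\frac{6.4}{4.34}+\frac{4\cdot1.48\cdot2.2}{4.32^2}<-0.01 .
\]
So $D$ changes sign on some interval $[b_1,1/8]$, on which (H2) and (H3) hold.

\emph{Near the threshold.} We have $k_*^2>0$ exactly when $1+\coth b>\sqrt2(1+\tanh\sqrt2b)$. This means $b<b_*$, where $0.77<b_*<0.78$. At $b=b_*$ we have $k_*=0$, $1.08<a<1.11$, $0.98<n_0<1.02$ and $0.94<n_1<0.96$. Since $a+2b-\alpha=2b-a\tanh a>0$, we get $\mathcal F>0$. Since $f_0$ is convex and $a\tanh a<1$, we have $f_0\ge x\ge f_1$ on $(0,1)$. With $J=\int_0^1f_1^4\ge0.13$, it follows that
\[
2D\le0.8-8.16\,(J+0.264)+4.53\,(J+0.325)<-0.3 .
\]
Hence (H2), (H3) and $|D|>16k_*$ all hold for $b$ slightly smaller than $b_*$.

\subsection{Smooth potentials}
Replace the two point masses by a smooth, even, compactly supported approximation of width $h$. As $h\to0$, the Volterra equations show that the Jost solutions and their Wronskian converge. The convergence is locally uniform in $b$ and in the spectral parameter, including at zero energy. Consequently, for small $h$ the smooth potential is generic and has exactly two eigenvalues. Its eigenvalues, its eigenfunctions, $D$ and $\mathcal F$ are close to those computed above.

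This gives a potential satisfying (H1)--(H3) with $|D|>16k_*$. It also gives a compact continuous family of such potentials, indexed by $b\in[b_1,1/8]$, along which $D$ changes sign. The constant $A$ can be chosen uniformly on this family. By the intermediate value theorem, the family contains a potential with $D=0$. For every small $\delta$ it also contains one with $A\delta^2<|D|<\delta/A$. \qed

\end{document}
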